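\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\renewcommand{\d}{{\rm d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{Functional sensitivity of the forced Burgers and KPZ equations:\\ an exact relation and the rate of decorrelation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the functional derivative of the height with respect to the initial condition, for the KPZ and Burgers equations forced by space-time white noise. We prove an exact relation, valid at all times, between the strength of this sensitivity coefficient and the rate at which it varies with the point of observation. For a wide class of initial conditions, the coefficients at two points a distance $r$ apart differ in mean total variation by at most $Crt^{-2/3}$. For flat and Brownian initial conditions we obtain the exact asymptotics. This also evaluates the density of shocks of the KPZ fixed point for Brownian data of any strength.
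\end{abstract}
\maketitle

\section{Introduction}

The Burgers and KPZ equations describe growing interfaces, directed polymers in random media and a simplified form of turbulence \cite{kpz,bk}. In units where the viscosity is $1/2$, the KPZ equation is
\begin{equation}
\partial_th=\tfrac12\partial_{xx}h+\tfrac12(\partial_xh)^2+\beta\xi,\qquad h(x,0)=\eta(x),
\label{kpz}
\end{equation}
and $u=-\partial_xh$ solves the forced Burgers equation. Here $\beta\ge0$, and $\xi$ is a space-time white noise independent of $\eta$.

The response to a variation of the initial condition is measured by the sensitivity coefficient
\[
K(x,y)=K_t(x,y)=\frac{\delta h(x,t)}{\delta\eta(y)},
\]
which is a probability density in $y$. Vall\'ee and Moreau \cite{vm} computed it for $\beta=0$. They found that it becomes independent of $x$ as $t\to\infty$ when $e^\eta$ is integrable, and they concluded qualitatively that sensitivity and spatial decorrelation go together. To make both notions quantitative, we put
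\begin{gather*}
J(x)=\int K(x,y)^2\,\d y,\qquad D(x,x')=\tfrac12\int|K(x,y)-K(x',y)|\,\d y,\\
Q(x,x')=\iint\sgn(y'-y)\,K(x,y)K(x',y')\,\d y\,\d y'.
\end{gather*}
The sensitivity $J$ is the variance of the linear response to a white-noise perturbation of $\eta$. The distance $D$ measures how much the coefficient still depends on $x$. For $x<x'$, the Karlin--McGregor formula identifies $Q$ with the probability that two independent polymers from $x$ and $x'$, in the same environment, do not meet.

For Eq.~(\ref{kpz}), convergence of polymer measures in total variation is proved without a rate in \cite{jrs}, and localization of $K$ is proved in \cite{dz}. At positive temperature, the closest quantitative result is that of Rassoul-Agha, Sepp\"al\"ainen and Shen \cite{rss} for the stationary inverse-gamma lattice polymer. There the non-meeting probability lies between $ct^{-2/3}$ and $C(\log t)^{10}t^{-2/3}$. Identities between meeting probabilities and height covariances were found in \cite{rszz,gqx,zhang}. At zero temperature, Zhang \cite{zhang} proved an asymptotic $t^{-2/3}$ law for Brownian data, whose constant is defined as a density of shocks. Gu, Quastel and Xian \cite{gqx} evaluated this density for flat data. Groeneboom \cite{gro} had evaluated it for the unforced inviscid equation with white-noise initial velocity.

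The purpose of this paper is to solve the problem for Eq.~(\ref{kpz}) itself, down to microscopic separations. Theorem 1 is an exact relation between $J$ and the local rate of change of $K$. Theorem 2 bounds $\E D$ and $\E Q$ by $C|x-x'|t^{-2/3}$ for general initial conditions, with no logarithmic loss. Theorem 3 gives the exact constant for flat and Brownian data, and evaluates Zhang's constant for every strength of the data. To our knowledge these results are new, apart from the zero-temperature flat constant of \cite{gqx}.

\section{The stochastic heat equation}

We begin with the linear equation $\partial_tZ=\frac12\partial_{xx}Z+\beta\xi Z$. Its sensitivity coefficient is its Green function $Z(x,y)=Z_t(x,y)$. Let $p_t$ be the heat kernel. We use three known facts.

(a) $Z$ is continuous, positive and totally positive, and has the semigroup property. The field $Z(x,y)/p_t(x-y)$ is stationary under separate translations of $x$ and $y$. Locally uniformly in $t>0$, it has moments of all positive and negative orders and is $\frac12$-H\"older in $y$ in every $L^p$ \cite{ajrs,mf}.

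(b) The ratio $[Z(x,y)Z(x',y')-Z(x,y')Z(x',y)]/[(x'-x)(y'-y)]$ extends to a continuous positive function with all moments \cite[Theorems 1.3 and 1.4]{lw}. Let $\rho(x,y)$ be its value at $x'=x$, $y'=y$, divided by $Z(x,y)^2$. The logarithm of a cross ratio is additive over rectangles, so
\begin{equation}
\log\frac{Z(x,y)Z(x',y')}{Z(x,y')Z(x',y)}=\int_x^{x'}\!\!\int_y^{y'}\rho .
\label{cross}
\end{equation}
By (a), $\rho$ is stationary and has all moments.

(c) Let $\beta=1$. Put $H(y)=\log Z(0,y)$, $\rho(y)=\rho(0,y)$ and $H_2=H+\log\rho$. Then $H$ and $H_2$ are the top two curves of the KPZ line ensemble \cite{ch}, \cite[Corollary 1.9]{nica}. Thus, given $H_2$ and the values of $H$ outside an interval, $H$ is a Brownian bridge on that interval, reweighted by $\exp(-\int e^{H_2-H})$.

Write $(g,\rho)=\int g\rho$ and $(g',H')=-\int H\,\d g'$, where $g\ge0$ is continuous, piecewise smooth and compactly supported. Let $\Psi$ be a functional of $H$, which may also depend on $H_2$ and $\eta$. Fact (c) and the Cameron--Martin formula give, for $\theta\ge0$,
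\begin{equation}
\E\Psi(H)=\E[\Psi(H-\theta g)\,\mathcal E_\theta],\qquad
\log\mathcal E_\theta=\theta(g',H')-\tfrac12\theta^2\|g'\|_2^2-(e^{\theta g}-1,\rho).
\label{cm}
\end{equation}
In particular $\mathcal E_\theta\le e^{\theta(g',H')}$. By (a) and (b), $(\mathcal E_\theta-1)/\theta$ converges in every $L^p$ as $\theta\downarrow0$. Suppose that $\Psi\in L^2$ has an $L^2$ derivative $\nabla_g\Psi$ in the direction $g$. Differentiating at $\theta=0$ gives
\begin{equation}
\E[\Psi\,(g,\rho)]=\E[\Psi\,(g',H')]-\beta^2\,\E\nabla_g\Psi .
\label{ibp}
\end{equation}
We have restored $\beta>0$ by scaling. For $\beta=0$ the formula is immediate, since $\rho=1/t=-H''$. Integration by parts for the KPZ line ensemble was used, for other purposes, by Dauvergne and Syed \cite{ds}. The choice $\Psi=1$ gives $\E\rho=1/t$, which is the mean non-crossing probability of De Luca and Le Doussal \cite{dl}.

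\section{The forced Burgers equation}

Let $\eta$ be continuous, with $\sup_y\eta(y)(1+|y|)^{-3/2}<\infty$ almost surely. The Hopf--Cole solution is $e^{h(x,t)}=\int Z(x,y)e^{\eta(y)}\d y$, so that
\[
K(x,y)=Z(x,y)\,e^{\eta(y)-h(x,t)} .
\]
Let $F(x,z)=\int_{-\infty}^zK(x,y)\,\d y$. We write $\langle\cdot\rangle$ for averages over $K(x,\cdot)$, with variable $Y$. Define the local rate
\begin{equation}
n(x)=\iint_{y<y'}K(x,y)K(x,y')\Big(\int_y^{y'}\rho(x,z)\,\d z\Big)\d y\,\d y'=\int\rho\,F(1-F)\,\d z .
\label{n}
\end{equation}

\medskip\noindent\textbf{Lemma 1.} \emph{For $x<x'$,}
\begin{equation}
D(x,x')\le Q(x,x')\le\int_x^{x'}n .
\label{DQ}
\end{equation}
\emph{Moreover $\liminf_{r\downarrow0}Q(x,x+r)/r\ge n(x)$ for every $x$, and the ratio converges to $n(x)$ for almost every $x$.}

\medskip\noindent\emph{Proof.} $Q$ is the integral over $y<y'$ of the nonnegative determinant $K(x,y)K(x',y')-K(x,y')K(x',y)$. Restricting the integral to $y<z<y'$ gives $Q\ge F(x,z)-F(x',z)\ge0$. The ratio $K(x',\cdot)/K(x,\cdot)$ is monotone, so the supremum of this difference over $z$ is $D$. The lower limit follows from Eq.~(\ref{cross}) and Fatou's lemma.

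Put $s(x,y)=\int_0^y\rho(x,z)\d z$ and $k(x,y)=Z(x,y)e^{\eta(y)}/Z(x,0)$. Equation (\ref{cross}) gives $\partial_xk=sk$. Given $\eta$, the integral of $|s|k$ over all $y$ and a bounded range of $x$ has finite mean. Hence $x\mapsto K(x,\cdot)$ is absolutely continuous in $L^1$, with
\begin{equation}
\partial_xK=(s-\langle s\rangle)K\quad\text{for almost every }x.
\label{dK}
\end{equation}
At such points $Q(x,x+r)/r\to n(x)$. Finally, for $x_1<x_2<x_3$,
\[
Q(x_1,x_2)+Q(x_2,x_3)-Q(x_1,x_3)=\int_{y_1<y_2<y_3}\det[K(x_i,y_j)]\ge0 .
\]
This is de Bruijn's formula. It holds because $\sgn(y_2-y_1)+\sgn(y_3-y_2)-\sgn(y_3-y_1)$ is the sign of the permutation that orders the $y_i$. So $\partial_{x'}Q(x,x')\le n(x')$ almost everywhere, which proves Eq.~(\ref{DQ}). \hfill$\square$

\medskip
From now on $B$ is a standard two-sided Brownian motion independent of $\xi$.

\medskip\noindent\textbf{Theorem 1.} \emph{Let $\eta=\eta_0+\sigma B$, where $\eta_0$ is deterministic and $C^2$, $\eta_0''$ is bounded, and $\eta_0(y)\le C(1+|y|)^{3/2}$. For all $\beta,\sigma\ge0$, $t>0$ and $x$,}
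\begin{equation}
\E n=2\,\E J-\frac{\beta^2+\sigma^2}{6}+\E\int\eta_0''\,F(1-F)\,\d z .
\label{main}
\end{equation}

\noindent\emph{Proof.} By translation we take $x=0$ and drop it from the notation. Then $K=e^V/\int e^V$ with $V=H+\eta$. For a functional $\Psi$ of the increments of $V$, Eq.~(\ref{ibp}) and Gaussian integration by parts in $B$ give
\begin{equation}
\E[\Psi\,(g,\rho-\eta_0'')]=\E[\Psi\,(g',V')]-(\beta^2+\sigma^2)\,\E\nabla_g\Psi .
\label{ibpV}
\end{equation}
By (a) and the Jensen bound $(\int e^V)^{-1}\le\int_0^1e^{-V}$, every $L^p$ norm of $K(z)$ and of $\Phi(z)=F(z)(1-F(z))$ is at most $C_pe^{-cz^2}$. Below, $O(\epsilon^a)$ denotes a term whose $L^p$ norms are at most $C_p\epsilon^ae^{-cz^2}$.

Apply Eq.~(\ref{ibpV}) with $\Psi=\Phi(z)$ and $g(y)=\epsilon^{-2}(\epsilon-|y-z|)_+$. Integrate over $z$ and let $\epsilon\to0$. The left side tends to $\E n-\E\int\eta_0''\Phi$. For the last term,
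\[
\nabla_gF(z)=\int_{-\infty}^zgK-F(z)\int gK\longrightarrow K(z)\big(\tfrac12-F(z)\big).
\]
Therefore $\int\E\nabla_g\Phi(z)\,\d z\to\frac12\int_0^1(1-2v)^2\d v=\frac16$.

It remains to show that the middle term tends to $2\E J$. Put
\[
\Delta=V(z+\epsilon)-V(z),\qquad\bar K=\frac1\epsilon\int_z^{z+\epsilon}K,\qquad G=1-F(z)-F(z+\epsilon).
\]
Since $\Phi(z+\epsilon)-\Phi(z)=\epsilon\bar KG$, summation by parts turns the middle term into $\epsilon^{-1}\E\int\Delta\bar KG\,\d z$. The increments of $V$ on $[z,z+\epsilon]$ are of order $\epsilon^{1/2}$ in every $L^p$. Expanding the exponentials gives
\[
\Delta\bar K=K(z+\epsilon)-K(z)+a\,\Delta\,K(z)+O(\epsilon^{3/2}),\qquad
a=\frac1\epsilon\int_z^{z+\epsilon}V-\frac{V(z)+V(z+\epsilon)}2 .
\]
After another summation by parts, the difference $K(z+\epsilon)-K(z)$ contributes
\[
\frac1\epsilon\,\E\int K(z)\,[F(z+\epsilon)-F(z-\epsilon)]\,\d z\longrightarrow2\,\E J .
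\]

In the term containing $a$, replacing $G$ by $1-2F(z)$ costs $O(\epsilon^2)$. Now $a=(f',V')$, where $f(y)=(y-z)(z+\epsilon-y)/2\epsilon$ on $[z,z+\epsilon]$ and $f=0$ elsewhere. Apply Eq.~(\ref{ibpV}) with $g=f$ and $\Psi=\Delta K(z)(1-2F(z))$. The function $f$ vanishes at $z$ and $z+\epsilon$, and $\int f=\epsilon^2/12$. So both $\Psi\,(f,\rho-\eta_0'')$ and $\nabla_f\Psi$ are $O(\epsilon^{5/2})$, and hence so is $\E[a\Psi]$. This term vanishes in the limit. \hfill$\square$

\medskip
In the setting of \cite{vm}, where $\beta=\sigma=0$, Eq.~(\ref{n}) reads $n=t^{-1}\int F(1-F)$. If $(1+|y|)e^{\eta(y)}$ is integrable, the dependence on $x$ therefore disappears like $1/t$. With forcing and $\eta_0=0$, Theorem 1 says that the mean dependence on $x$ is exactly twice the excess of $\E J$ over $(\beta^2+\sigma^2)/12$. In particular, $\E J$ never falls below this value.

\section{General initial conditions}

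In this section $\beta=1$, $t\ge2$ and $T=t^{2/3}$.

\medskip\noindent\textbf{Theorem 2.} \emph{Suppose that}
\[
\eta(y)\le A\sqrt T\,(1+|y|/T)^{3/2}\ \text{ for all }y,\qquad\eta\ge-A\sqrt T\ \text{ on }[0,1],
\]
\emph{where $A\ge0$ depends only on $\eta$ and has all moments. Then, for $0\le x<x'\le T$,}
\[
\E n(x)\le C/T,\qquad\E D(x,x')\le\E Q(x,x')\le C(x'-x)/T .
\]
\emph{Moreover, the pairs with $y'-y<\delta T$ in Eq.~(\ref{n}) contribute at most $C\delta^{1/4}/T$ to $\E n(x)$. The constant depends only on the moments of $A$.}

\medskip
The hypothesis holds uniformly in $t$ for $\eta=\sigma B$. It also holds for every deterministic continuous $\eta$ with $\eta(y)\le C(1+|y|)^{1/2}$. No other regularity is needed.

\medskip\noindent\emph{Proof.} By Lemma 1 it suffices to treat $n$. We translate $x$ to $0$. This multiplies $A$ by at most $3$ and moves $[0,1]$ to a unit interval inside $[-T,T]$.

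Put $\hat H(y)=H(y)+y^2/2t$, so that $(\hat H,\rho)$ is stationary. By \cite[Theorem 1.3]{cgh}, uniformly in $t\ge2$ and $\ell\le T$,
\begin{equation}
\mathbb P\big(\osc_{[0,\ell]}\hat H\ge s\sqrt\ell\,\big)\le Ce^{-cs^{9/8}} .
\label{osc}
\end{equation}
For $\ell=2^{-m}T$, define cells $I_k=[k\ell,(k+1)\ell)$ and blocks $U_b=[bT,(b+1)T)$. We write $K(I)$ and $\rho(I)$ for integrals over $I$. Let
\[
\Omega_b=\ell^{-1/2}\sup\big\{|\hat H(y)-\hat H(y')|:\ |y-y'|\le15\ell,\ \ y,y'\text{ within }10T\text{ of }U_b\big\},
\]
and let $\Omega_b^*$ be the same quantity for $\ell=T$. A union bound gives $\E e^{p\Omega_b}\le C_pT/\ell$ for every $p$. By Jensen's inequality, $\E e^{p\Omega_b}\le C_{p,\epsilon}(T/\ell)^\epsilon$ for every $\epsilon>0$. We fix $\epsilon=1/32$.

\medskip\noindent\emph{Step 1: localization.} The variable $A'=A+C\sum_b(1+|b|)^{-3/2}\Omega_b^*$ has moments bounded uniformly in $t$. With $v=y/T$ and $V=H+\eta$,
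\[
V(y)-H(0)\le\sqrt T\,\big[A'(1+|v|)^{3/2}-v^2/2\big],\qquad\log\int e^V-H(0)\ge-\sqrt T\,(3A'+1).
\]
Hence $R=C(1+A')^2$ has bounded moments and satisfies
\begin{equation}
K(y)\le T^{-1}e^{-\sqrt Tv^2/4}\ \text{ for }|v|\ge R,\qquad|h(0,t)-H(0)|\le C\sqrt T\,R^2 .
\label{loc}
\end{equation}
In particular, $\Lambda_b=K(U_b)^{1/(2\sqrt T)}$ satisfies $\|\Lambda_b\|_p\le C_p(1+|b|)^{-3}$ for every $p$.

\medskip\noindent\emph{Step 2: expectations weighted by $\rho$.} Let $g$ be the trapezoid equal to $1$ on $U_b$, with slopes $\pm1/T$. By Eq.~(\ref{osc}), $\|(g',H')\|_2\le CT^{-1/2}$. Suppose that $\Psi\ge0$ and $\Psi(H+\theta g)\ge e^{-\alpha\theta/\sqrt T}\Psi(H)$ for $\theta\ge0$. Equation (\ref{cm}) gives $\E[\Psi\mathcal E_\theta]\ge e^{-\alpha\theta/\sqrt T}\E\Psi$, with equality at $\theta=0$. Differentiating there yields
\begin{equation}
\E[\rho(U_b)\Psi]\le C(1+\alpha)\,T^{-1/2}\|\Psi\|_2 .
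\label{palm}
\end{equation}
Adding $\theta g$ to $H$ changes each of $\log\Lambda_a$, $\Omega_a$ and $\Omega_a^*$ by at most $15\theta/\sqrt T$. So Eq.~(\ref{palm}) applies to sums and products of fixed powers of $\Lambda_a$, $e^{\Omega_a}$ and $e^{\Omega_a^*}$.

\medskip\noindent\emph{Step 3: two separated cells rarely have comparable mass.} Let $i\le k\le j$ and $j-i\ge3$. Put $I_{ij}=I_{i-1}\cup\dots\cup I_{j+1}$, and let $U_a$ and $U_{a'}$ be the blocks containing $I_i$ and $I_j$. We claim that
\begin{equation}
\E[\rho(I_k)K(I_i)K(I_j)]\le C\ell^{-1/2}\,\E[\rho(I_k)K(I_{ij})\Psi_{aa'}],\qquad
\Psi_{aa'}=\Lambda_a\Lambda_{a'}e^{2\Omega_a+2\Omega_{a'}} .
\label{tie}
\end{equation}
With $\Theta=\sqrt{K(I_i)K(I_j)}/(K(I_i)+K(I_j))$, we have $K(I_i)K(I_j)\le\Theta K(I_{ij})\Lambda_a\Lambda_{a'}$. One of $j-k$ and $k-i$ is at least $2$. The two cases are treated alike, so assume $j-k\ge2$.

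Let $g$ equal $1$ on $I_j$, be linear on $I_{j\pm1}$, and vanish elsewhere. Replace $H$ by $H-\theta g$, with $0\le\theta\le\sqrt\ell$. Then $\rho(I_k)$ is unchanged, $K(I_{ij})$ decreases, and each $\Lambda$ grows by a factor at most $e^{1/2}$. The factor $\Theta$ becomes $1/[2\cosh((\theta-\theta_0)/2)]$ for some $\theta_0$, and its integral over $\theta$ is at most $\pi$. Also $\mathcal E_\theta\le e^{2\Omega_{a'}+2}$. Applying Eq.~(\ref{cm}) to $\rho(I_k)\Theta K(I_{ij})\Lambda_a\Lambda_{a'}$ and averaging over $\theta\in[0,\sqrt\ell\,]$ proves the claim.

\medskip\noindent\emph{Step 4: $\rho$ is not enhanced near the mass of $K$.} Let $\ell\le T/2$ and $I_k^+=I_{k-7}\cup\dots\cup I_{k+7}$. We claim that
\begin{equation}
X_b=\sum_{I_k\subset U_b}\rho(I_k)K(I_k^+)\quad\text{satisfies}\quad\E X_b\le CT^{-1/2}(\ell/T)^{1-6\epsilon} .
\label{key}
\end{equation}
Since $\E\rho(U_b)=T^{-1/2}$, we may assume that $T/\ell$ is large. Condition on $\eta$. By stationarity we may take $b=0$, with $K$ proportional to $e^H\d\mu$ for a deterministic measure $\mu$. The estimates will not depend on $\mu$. Put
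\[
M=(T/\ell)^\epsilon,\qquad\ell'=\ell M^2,\qquad S=T/M^2,\qquad\text{so that }\ell'\le S/2\le T/4 .
\]

Fix a cell $I\subset U_0$ and write $I^+=[q,q']$. Call $I$ good if $\osc_{I^+}H\le\sqrt{\ell'}$ and the increments of $H$ over $[q-T,q]$ and $[q',q'+T]$ are at most $M\sqrt T$ in absolute value. If some cell is not good, then $\Omega_0+\Omega_0^*\ge M-C$. By Eq.~(\ref{palm}), such cells contribute at most $CT^{-1/2}(T/\ell)e^{-M}$, which is negligible.

Now condition on $H_2$ and on $H$ outside $(q-T,q)\cup(q',q'+T)$. This determines $\rho(I)$ and whether $I$ is good. On the two intervals, the weight in (c) is an increasing function of $H$, while $K(I^+)$ is a decreasing function. Brownian bridges have nonnegative covariances and so are positively associated \cite{pitt}. The conditional mean of $K(I^+)$ is therefore at most its mean under unweighted bridges.

Let $I^*=[q-S,q'+S]$. Put $w=H-H(q)$ to the left of $I^+$ and $w=H-H(q')$ to its right. For a good cell,
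\[
K(I^+)\le\mathcal R=\frac{e^{\sqrt{\ell'}}\mu(I^+)}{e^{\sqrt{\ell'}}\mu(I^+)+\int_{I^*\setminus I^+}e^w\,\d\mu} .
\]
Consider a bridge of length $T$ with total increment $|v|\le M\sqrt T$. On $[0,S]$, its density with respect to Brownian motion is
\[
p_{T-S}(v-w_S)/p_T(v)\le\sqrt2\,e^{|w_S|/\sqrt S},
\]
which is bounded in every $L^p$. By H\"older's inequality, the conditional mean of $K(I^+)$ is at most $C(\E_0\mathcal R)^{1-\epsilon}$. Here, under $\E_0$, the two halves of $w$ are independent Brownian motions.

Realize these halves as the outward increments of one two-sided Brownian motion $W$, the same for all cells. Write $K^f_O$ for $e^f\d\mu$ normalized on a set $O$. Let $I^{++}$ be the $\ell'$-neighbourhood of $I^+$. Let $\phi$ equal $2\sqrt{\ell'}$ on $I^+$ and decrease linearly to $0$ at the ends of $I^{++}$, so that $\|\phi'\|_2^2=8$. The event $\osc_{I^+}W\le\sqrt{\ell'}$ is independent of $w$ and has probability at least $c>0$. On this event $\mathcal R\le K^{W+\phi}_{I^*}(I^{++})$. The Cameron--Martin formula and H\"older's inequality then give
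\[
\E_0\mathcal R\le C\pi_I^{1-\epsilon},\qquad\pi_I=\E_0K^W_{I^*}(I^{++}).
\]

Cut the line into pieces $O$ of length $S/2$. Every piece that meets $I^{++}$ lies in $I^*$, so $K^W_{I^*}(I^{++})\le\sum_OK^W_O(I^{++}\cap O)$. As $I$ ranges over $U_0$, at most $CM^2$ pieces occur, and each point lies in at most $CM^2$ of the sets $I^{++}$. Hence $\sum_I\pi_I\le CM^4$. There are $T/\ell$ cells, so concavity gives
\[
\sum_I\pi_I^{(1-\epsilon)^2}\le C(T/\ell)^{2\epsilon}M^4=C(T/\ell)^{6\epsilon}.
\]
Since $\E\rho(I)=\ell/t=T^{-1/2}\ell/T$, Eq.~(\ref{key}) follows.

\medskip\noindent\emph{Step 5: summation over scales.} For the pairs with $y'-y\ge3T$ in Eq.~(\ref{n}), use Eqs.~(\ref{tie}) and (\ref{palm}) with $\ell=T$. Their contribution to $\E n$ is at most
\[
\frac CT\sum_{i<j}(j-i+1)(1+|i|)^{-3}(1+|j|)^{-3}\le\frac CT .
\]
For the pairs with $3\ell\le y'-y<6\ell$, where $\ell\le T/2$, the cells of $y$ and $y'$ satisfy $3\le j-i\le6$. Thus $I_{ij}\subset I_k^+$. By Eq.~(\ref{tie}), these pairs contribute at most $C\ell^{-1/2}\sum_b\E[X_b\Psi_b]$, where $\Psi_b$ is the sum of the $\Psi_{aa'}$ over $|a-b|,|a'-b|\le3$. We have $X_b\le\rho(U_b)$. H\"older's inequality and Eqs.~(\ref{palm}) and (\ref{key}) give
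\[
\E[X_b\Psi_b]\le(\E X_b)^{1-\epsilon}\big(\E[\rho(U_b)\Psi_b^{1/\epsilon}]\big)^\epsilon\le CT^{-1/2}(\ell/T)^{1-8\epsilon}(1+|b|)^{-3}.
\]
Since $8\epsilon=1/4$, the scale $\ell$ contributes at most $C(\ell/T)^{1/4}/T$. Summing over dyadic $\ell$ proves the theorem. \hfill$\square$

\section{Flat and Brownian initial conditions}

Let $\eta=\sigma B$ with $\sigma\ge0$, so that the initial velocity is zero or a white noise. By stationarity, $N(t)=\E n(x)$ and $m(t)=\E h(x,t)$ do not depend on $x$.

\medskip\noindent\textbf{Lemma 2.} \emph{The function $N$ is nonincreasing, and}
\begin{equation}
m'(t)=-\frac{\beta^4}{24}+\frac{\sigma^2-\beta^2}{4}\,N(t).
\label{mean}
\end{equation}
\emph{In the stationary case $\sigma=\beta=1$, with $x=0$,}
\begin{equation}
N(t)=2\,\frac{\d^2}{\d t^2}\,\E\langle Y^2\rangle .
\label{gk}
\end{equation}

\noindent\emph{Proof.} Let $s<t$. By the semigroup property, $K_t(x,y)=\int P(x,w)K_s(w,y)\,\d w$, where $P$ is a totally positive probability kernel. Let $G(x,w)=\int_{-\infty}^wP(x,\cdot)$. By Eq.~(\ref{DQ}) at time $s$,
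\begin{align*}
Q_t(0,r)&=\iint_{w<w'}[P(0,w)P(r,w')-P(0,w')P(r,w)]\,Q_s(w,w')\,\d w\,\d w'\\
&\le\int[G(0,z)-G(r,z)]\,n_s(z)\,\d z .
\end{align*}
By stationarity, the mean of the right side is $\E\big[n_s(0)\int[G(-z,0)-G(r-z,0)]\,\d z\big]$. This is at most $rN(s)$, because $G(\cdot,0)$ is monotone with values in $[0,1]$. Lemma 1 and Fatou's lemma give $N(t)\le N(s)$.

By time reversal, $Z_t(0,\cdot)$ has the law of the solution of the stochastic heat equation started from $\delta_0$. For smooth $\eta$, It\^o's formula therefore gives
\[
\frac{\d}{\d t}\E h(0,t)=\tfrac12\,\E\langle\eta''+\eta'^2\rangle-\tfrac12\beta^2\,\E J .
\]
Take $\eta=\eta_0+\sigma B_\delta$, where $\eta_0=-\gamma y^2/2$ with $\gamma\ge0$, and $B_\delta$ is a symmetric mollification of $B$. Let $c_\delta$ be the covariance function of $B_\delta'$, and put $\Gamma_y=\int_0^{Y-y}c_\delta$. Gaussian integration by parts gives
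\begin{align*}
\E[B_\delta'(y)K(y)]&=-\sigma\,\E[K(y)\langle\Gamma_y\rangle],\\
\E[B_\delta''(y)K(y)]&=\sigma\,\E\big[K(y)\big(\langle c_\delta(Y-y)\rangle-c_\delta(0)\big)\big],\\
\E[B_\delta'(y)^2K(y)]&=c_\delta(0)\,\E K(y)+\sigma^2\,\E\big[K(y)\big(2\langle\Gamma_y\rangle^2-\langle\Gamma_y^2\rangle\big)\big].
\end{align*}
The terms in $c_\delta(0)$ cancel in $\E\langle\eta''+\eta'^2\rangle$. As $\delta\to0$ we have $\langle\Gamma_y\rangle\to\frac12-F(y)$, $\langle\Gamma_y^2\rangle\to\frac14$ and $\langle c_\delta(Y-y)\rangle\to K(y)$. The moment bounds in (a) justify these limits under the integrals, locally uniformly in $t$. Using $\int_0^1[2(\frac12-v)^2-\frac14]\,\d v=-\frac1{12}$, we obtain
\begin{equation}
\frac{\d}{\d t}\E h(0,t)=\frac{\sigma^2-\beta^2}2\,\E J-\frac{\sigma^4}{24}-\frac\gamma2+\frac{\gamma^2}2\,\E\langle Y^2\rangle-\frac{\gamma\sigma^2}2\,\E\int F(1-F).
\label{ito}
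\end{equation}
For $\gamma=0$, substituting Theorem 1 gives Eq.~(\ref{mean}).

Now let $\beta=1$, and read Eqs.~(\ref{mean}) and (\ref{ito}) in integrated form over a compact time interval. Differentiating Eq.~(\ref{ito}) at $\gamma=0+$, with $\sigma=1$, gives
\[
\frac{\d}{\d t}\E\langle Y^2\rangle=1+\E\int F(1-F).
\]
Gaussian integration by parts also gives $\partial_\sigma m=\E\langle B(Y)\rangle=\sigma\,\E\int F(1-F)$. Since $N$ is continuous in $\sigma$, differentiating Eq.~(\ref{mean}) at $\sigma=1$ yields $\frac{\d}{\d t}\E\int F(1-F)=N/2$. This proves Eq.~(\ref{gk}). \hfill$\square$

\medskip
For $\beta=0$, Eq.~(\ref{mean}) says that the mean energy $\frac12\E u^2$ equals $\sigma^2N/4$. This is a viscous form of Groeneboom's relation \cite{gro}.

We now set $\beta=1$ and turn to the long time limit. Let $\mathcal S$ be the Airy sheet, independent of $B$. Thus $\mathcal S(0,y)+y^2$ is the Airy$_2$ process. Put
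\[
f(x,y)=\mathcal S(x,y)+\sqrt2\,\sigma B(y),\qquad\chi_\sigma=\max_yf(0,y).
\]
For each fixed $x$, $f(x,\cdot)$ almost surely has a unique maximizer $y_\sigma(x)$. Let $\mathcal Y$ be the set of its values at the dyadic points of $[0,1]$. Zhang \cite[Proposition 2.3]{zhang} proved that
\begin{equation}
\lambda_\sigma:=\E[\#\mathcal Y-1]=\lim_{r\downarrow0}r^{-1}\,\mathbb P\big(y_\sigma(0)\ne y_\sigma(r)\big)\in(0,\infty).
\label{lam}
\end{equation}
This is the density of shocks of the KPZ fixed point at time one. For flat data, $\lambda_0=-\frac43\E\chi_0$ by \cite[Proposition 2.2]{gqx}.

\medskip\noindent\textbf{Theorem 3.} \emph{Let $\sigma\ge0$. As $t\to\infty$, for any $r=r(t)>0$ with $r=o(t^{2/3})$,}
\begin{equation}
\frac{\E D(0,r)}r\sim\frac{\E Q(0,r)}r\sim N(t)=2\,\E J-\frac{1+\sigma^2}6\sim\frac{\lambda_\sigma}{2^{1/3}\,t^{2/3}} .
\label{asym}
\end{equation}
\emph{The constants are}
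\begin{equation}
\lambda_\sigma=\frac{4\,\E\chi_\sigma}{3(\sigma^2-1)}\quad(\sigma\ne1),\qquad\qquad\lambda_1=\frac{16}9\,\E\big[y_1(0)^2\big].
\label{const}
\end{equation}

\noindent\emph{Proof.} Put $L=2^{1/3}t^{2/3}$. By \cite{wu}, see also \cite[Theorem 5.6]{vw},
\[
(2/t)^{1/3}\big[\log Z_t(Lx,Ly)+t/24+\eta(Ly)\big]\longrightarrow f(x,y)
\]
in law, locally uniformly. From any sequence of times we may extract a subsequence and a coupling in which this convergence is almost sure, and in which the radii $R$ of Eq.~(\ref{loc}) at the points $0$ and $L$ stay bounded. Since $F(x,z)$ is monotone in $x$, Eq.~(\ref{loc}) controls the tails of $K$ uniformly between these points.

By Laplace's method, the law of $Y/L$ under $K(Lx,\cdot)$ then concentrates on the maximizers of $f(x,\cdot)$. More precisely, let $O$ be an open set containing all the maximizers for $x$ in a compact subset of $[0,1]$. The mass of $O$ tends to $1$ uniformly on that subset.

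The variable $(H(0)+t/24)/t^{1/3}$ has moments bounded uniformly in $t\ge2$ \cite{cg}. With Eq.~(\ref{loc}), this gives uniform integrability, and so
\begin{equation}
\frac{m(t)+t/24}{(t/2)^{1/3}}\to\E\chi_\sigma,\qquad\frac{\E\langle Y^2\rangle}{L^2}\to\E\big[y_\sigma(0)^2\big].
\label{mom}
\end{equation}

\medskip\noindent\emph{Lower bound.} Fix $a\in(0,1)$ and let $k=\lfloor aL/r\rfloor$. Stationarity and the triangle inequality give $k\,\E D(0,r)\ge\E D(0,kr)$. On the event $y_\sigma(0)\ne y_\sigma(a)$, we have $D(0,kr)\to1$. Letting $t\to\infty$ and then $a\to0$ gives
\[
\liminf L\,\E D(0,r)/r\ge\lambda_\sigma .
\]
By Lemma 1, $\E D(0,r)\le\E Q(0,r)\le rN$. So Eq.~(\ref{asym}) will follow once we show that $\limsup LN\le\lambda_\sigma$.

\medskip\noindent\emph{Upper bound for $\sigma=0$.} Equations (\ref{mean}) and (\ref{mom}) give $\int_1^tN\sim-4(t/2)^{1/3}\E\chi_0$. Since $N$ is monotone, this relation may be differentiated. Hence $LN\to-\frac43\E\chi_0=\lambda_0$.

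\medskip\noindent\emph{Upper bound for $\sigma>0$.} We first show that almost surely no $x$ has three maximizers. Fix three disjoint compact intervals with rational ends, in increasing order. Let $f_1,f_2,f_3$ be the maxima of $f(x,\cdot)$ on them. Then
\[
f_2-f_1=\zeta_1+\phi_1(x),\qquad f_3-f_2=\zeta_2+\phi_2(x),
\]
where $\zeta_1,\zeta_2$ are the increments of $\sqrt2\sigma B$ across the two gaps. They are independent of each other and of $(\phi_1,\phi_2)$. Total positivity passes to the limit and shows that $\phi_1$ is nondecreasing. So only countably many level sets of $\phi_1$ have more than one point. Almost surely, then, $f_1=f_2$ has at most one solution $x$, and $f_2\ne f_3$ at that point.

By monotonicity and continuity, the smallest and largest maximizers at $x\in(0,1)$ are the one-sided limits of $y_\sigma$ along dyadic points. As $\mathcal Y$ is finite, it follows that $\mathcal Y$ contains every maximizer for every $x\in[0,1]$.

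Choose a grid of mesh $\delta$ that almost surely avoids $\mathcal Y$, and dilate it by $L$. Let $P_k(x)$ be the mass of its $k$th cell under $K(x,\cdot)$, and let $F_k=\sum_{i\le k}P_i$. By Theorem 2, the pairs $y,y'$ lying in the same cell contribute at most $C\delta^{1/4}$ to $LN=\E\int_0^Ln$. By Eq.~(\ref{dK}), the other pairs contribute $\E\Sigma$, where
\[
\Sigma=\int_0^L\sum_{k<l}(P_kP_l'-P_lP_k')\,\d x=\sum_k\int_0^LP_k\,(-\d F_k-\d F_{k-1}).
\]
Each $F_k$ is nonincreasing, and
\[
\sum_k[F_k(0)-F_k(L)]\le1+\frac{\langle Y\rangle_{x=L}-\langle Y\rangle_{x=0}}{\delta L}.
\]
By Eq.~(\ref{loc}), the right side is bounded in $L^2$, and almost surely in our coupling. In particular $\Sigma$ is uniformly integrable.

Let $k_1<\dots<k_p$ be the cells that meet $L\mathcal Y$. The total mass of the other cells tends to $0$ uniformly in $x$, so their terms in $\Sigma$ tend to $0$. The monotone functions $F_{k_1-1}$ and $1-F_{k_p}$ tend to $0$ uniformly, and so do the differences $F_{k_{j+1}-1}-F_{k_j}$. Each $P_k$ has variation at most $2$. An integration by parts therefore lets us replace $\d F_{k_{j+1}-1}$ by $\d F_{k_j}$, and
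\[
\Sigma=\sum_{j<p}\int_0^L(P_{k_j}+P_{k_{j+1}})(-\d F_{k_j})+o(1)\le p-1+o(1)\le\#\mathcal Y-1+o(1).
\]
Thus $\limsup LN\le\lambda_\sigma+C\delta^{1/4}$ for every $\delta>0$. This proves Eq.~(\ref{asym}).

\medskip\noindent\emph{The constants.} Integrating Eq.~(\ref{mean}) and comparing with Eq.~(\ref{mom}) gives $\E\chi_\sigma=\frac34(\sigma^2-1)\lambda_\sigma$. For $\sigma=1$, integrating Eq.~(\ref{gk}) twice gives $\E\langle Y^2\rangle\sim\frac98\,2^{-1/3}\lambda_1t^{4/3}$. Comparison with Eq.~(\ref{mom}) gives the value of $\lambda_1$. \hfill$\square$

\medskip
For flat data, $2^{2/3}\chi_0$ has the GOE Tracy--Widom law, whose mean is $-1.2065\ldots$ Therefore
\[
\E D(0,r)\sim0.804\ldots\,r\,t^{-2/3},\qquad\E J-\tfrac1{12}\sim0.402\ldots\,t^{-2/3}.
\]
For stationary data, the density of $y_1(0)$ is the Pr\"ahofer--Spohn scaling function \cite{pim}, whose second moment is $0.5105\ldots$ \cite{ps}. This gives $\lambda_1\approx0.908$ and $\E D(0,r)\sim0.720\ldots\,r\,t^{-2/3}$.

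\section{Conclusion}

The link between sensitivity and decorrelation suggested in \cite{vm} takes the exact form of Eq.~(\ref{main}). For flat and Brownian data, the mean sensitivity decreases monotonically to the positive value $(1+\sigma^2)/12$. Its excess over this value is half the mean rate at which the coefficient varies with $x$. The solution thus remains sensitive to its initial condition for all time, and the dependence on the point of observation disappears exactly as the sensitivity reaches its lowest value. Both happen at the rate $t^{-2/3}$.

Theorem 3 shows that the bound of Theorem 2 is sharp. It also shows that, to leading order, all the microscopic dependence on $x$ comes from macroscopic shocks. Finally, Eq.~(\ref{const}) evaluates the constant in the tail $\lambda_1rt^{-2/3}$ of the coalescence time of semi-infinite geodesics in the directed landscape \cite[Corollary 2.4]{zhang}.

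Our proofs rely on total positivity and on the Gibbs property (c). They do not cover a spatially smooth forcing or higher dimensions, where the corresponding rates remain to be found.

\end{document}
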